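\documentclass[11pt,a4paper]{article}
\usepackage[margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}\newcommand{\wC}{\widehat{\mathbb C}}
\newcommand{\wZ}{\widehat Z}\newcommand{\oZ}{\overline Z}
\newcommand{\area}{\operatorname{area}}\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}\newcommand{\intr}{\operatorname{int}}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
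\newcommand{\id}{\mathrm{id}}\newcommand{\eps}{\varepsilon}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=2pt}
\title{Zero area of Diophantine Siegel Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Julia set of $e^{2\pi i\theta}z+z^2$ has zero area for every
Diophantine $\theta$, and for a class of Liouville numbers as well. This extends
the zero-area theorem of Petersen and Zakeri, which requires
$\log a_n=O(\sqrt n)$.
\end{abstract}

\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

Let $\theta=[0;a_1,a_2,\ldots]$ be irrational, with convergents $p_n/q_n$, and put
\[
 f_\theta(z)=e^{2\pi i\theta}z+z^2 .
\]
The number $\theta$ is \emph{Diophantine} if $\log q_{n+1}=O(\log q_n)$. In this
case $f_\theta$ has a Siegel disk, and Herman showed that its boundary contains
the critical point \cite{Herman}. The area of the Julia set has been determined
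only under much stronger assumptions. It is zero when the $a_n$ are bounded
\cite{Petersen,McM98}, and Petersen and Zakeri proved that it is zero when
$\log a_n=O(\sqrt n)$ \cite{PZ}. Their condition comes from the integrability
needed in a surgery, and later work on that surgery gained logarithmic factors
\cite{Shen}. A Diophantine number, by contrast, may have doubly exponential
entries. Some arithmetic condition is necessary, since Buff and Ch\'eritat
constructed quadratic Siegel Julia sets of positive area \cite{BC}. Ch\'eritat
asked which rotation numbers give positive area, and how this is related to the
position of the critical point \cite{Cheritat}; see \cite[Section 1]{QQ} and
\cite[Section 1.1]{Lim} for recent accounts.

Avila and Lyubich studied the area of Feigenbaum Julia sets by comparing orbits
that land at a deep renormalization level with orbits that are lost on the way
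\cite{AL08}. Dudko and Sutherland turned this into a finite test \cite{DS}. For
the quartic Fibonacci map, Zhang recently transported a landing set and a loss
set by the same inverse branches, and compared their areas using Koebe
distortion and the disjointness of the loss copies \cite{Zhang}. We apply this
pairing to Siegel polynomials. An orbit is now lost when it falls into the
Siegel disk.

Write $\log_s$ and $\exp_s$ for the $s$-fold iterates of $\log$ and $\exp$.

\begin{theorem}[Diophantine Siegel Julia sets have zero area]\label{thm:main}
Suppose that, for some integer $s\ge1$,
\begin{equation}\label{eq:arith}
 \log_s q_{n+1}=O(\log_s q_n)\qquad(n\to\infty).
\end{equation}
Then $\area J(f_\theta)=0$. In particular, this holds for every Diophantine
$\theta$.
\end{theorem}

The case $s=2$ already includes Liouville numbers, such as the one with
$a_{n+1}=q_n^{\,n}$. By Liouville's inequality and Baker's theorem
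\cite[Theorem 3.1]{Baker}, the irrational numbers in the next statement are
Diophantine. The Petersen--Zakeri condition is not known even for
$\theta=\sqrt[3]2-1$.

\begin{corollary}
Let $\theta$ be irrational. If $\theta$ or $e^{2\pi i\theta}$ is algebraic, then
$\area J(f_\theta)=0$.
\end{corollary}

We work with approximations of $\theta$ whose entries are eventually equal to
one, and prove estimates that are uniform in the approximation. At level $m$
we define a \emph{landing set} $X_m$ of points that enter a thin neighborhood
of the boundary of the Siegel disk $Z$. The \emph{loss set} $L_m$ consists of the
points that fall into $Z$ at a depth in a prescribed interval. If such points
fill a proportion $\delta_m$ of every level-$m$ cell, the pairing gives
\[
 \delta_m\area X_m\le C\area L_m .
\]
In the limit, $X_m$ contains almost all of $J(f_\theta)$. Disjoint depth
intervals give disjoint loss sets, whose total area is finite. It is therefore
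enough to find levels with disjoint depth intervals and
$\sum\delta_{m_i}=\infty$. This is Theorem~\ref{thm:criterion}.

There is no stationary renormalization here, and our lower bound for $\delta_m$
tends to zero. What makes the series diverge is that the Siegel disk can have
a much larger area in a cell than the largest round disk it contains there.
We show that a fixed fraction of any cell of height $Y$ is covered by deeper
cells of height $e^{\kappa Y}$. A cell of sufficiently large height lies in $Z$.
Under \eqref{eq:arith} very few repetitions are needed, and we obtain
$\delta_{m_i}\ge(\log i)^{-A}$.

The deep input is the a priori bounds of Dudko and Lyubich \cite{DL}, stated in
P2 and P3 below. We derive from them the coordinates we need, using classical
potential theory. No computation is involved.

\begin{remark}[Related results and the origin of the ingredients]
Exponential growth of heights under renormalization is the mechanism behind
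Yoccoz's description of the Herman numbers \cite{Yoccoz02}.
Lemma~\ref{lem:climb} is a relative of the Buff--Ch\'eritat estimate that a
perturbed Siegel disk keeps half of the area \cite{BC}, and
Lemma~\ref{lem:bubble} is a form of McMullen's lemma on nearby critical points
\cite{McM98}. Our height coordinate plays the role of the sector
renormalizations of Yoccoz \cite{Yoccoz95} and Dudko--Lyubich.

Lim used the Dudko--Lyubich bounds to prove that the \emph{postcritical} set of
$f_\theta$ always has zero area \cite{Lim}. Qiao and Qu combined them with the
trapping disks of \cite{AL22} to obtain positive area for certain rotation
numbers, with a Cremer point or with the critical point off the Siegel
boundary \cite{QQ}. We do not claim that \eqref{eq:arith} is sharp, and our
method says nothing about Cremer points.
\end{remark}

Part~I constructs the height coordinate, pairs landing points with copies of
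cells, and proves the criterion. Part~II studies the return map at large
heights, compares consecutive levels, and verifies the criterion under
\eqref{eq:arith}.

\part*{\Large Part I. The landing--loss criterion}
\addcontentsline{toc}{part}{Part I. The landing--loss criterion}

\section{Preliminaries: tiles, outer bounds and pseudo-Siegel disks}

\subsection{Normalization}
Put $\ell_m=|q_m\theta-p_m|$. Then
\[
 \tfrac12<q_{m+1}\ell_m<1,\qquad
 a_{m+2}<\ell_m/\ell_{m+1}<a_{m+2}+1,\qquad \ell_{m+2}<\ell_m/2 .
\]
Any $q_{m+1}$ consecutive points of an orbit of the rotation by $\theta$ cut
$\R/\mathbb Z$ into arcs of length $\ell_m$ or $\ell_m+\ell_{m+1}$.

Except in Sections~\ref{sec:criterion} and~\ref{sec:conclusion}, $\theta$ is
\emph{eventually golden}: $a_n=1$ for all large $n$. We write $f=f_\theta$, $c$ for
the critical point, $v=f(c)$, $Z$ for the Siegel disk, and
$\Omega=\C\setminus\oZ$. The $\Omega$-distance is the hyperbolic distance in
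$\Omega$. The level $m$ is always at least an absolute constant $m_0$, which we
increase finitely many times. When $m$ is fixed we write
\[
 N=q_{m+1},\qquad \ell=\ell_m .
\]
Unless stated otherwise, the constants in $\lesssim$, $\asymp$, ``bounded'' and
``definite'' are independent of $\theta$ and $m$. Green functions are normalized
to be $-\log|z|$ in $\D$ and are extended by zero.

We use Koebe's theorem in the following form. Suppose a germ continues along
a path of length at most $M\rho$, and is univalent on the disk of radius $\rho$
about each point of the path. Then the modulus of its derivative varies along
the path by a factor depending only on $M$.

\subsection{Known results used in the proof}

\paragraph{P1. The Siegel disk.}
For $\theta$ of bounded type, $Z$ is a quasidisk, $c\in\partial Z$, and the
linearization extends to a conjugacy between $f|\oZ$ and the rotation of
$\overline\D$ \cite{Douady}. It defines the \emph{combinatorial length} on
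$\partial Z$, of total mass one. On subsets of $\oZ$, the symbol $f^{-j}$ denotes
the inverse of $f^j|\oZ$. Put $c_j=f^j(c)\in\partial Z$ for $j\in\mathbb Z$. The
points $c_0,c_{-1},\ldots,c_{1-N}$ cut $\partial Z$ into the \emph{tiles} of level
$m$. The critical values of $f^j$ in $\C$ are $c_1,\ldots,c_j$, so $\Omega$
contains no critical value of any iterate.

\paragraph{P2. Uniform outer bounds.}
Let $I\subset\partial Z$ be an arc of combinatorial length $\ell_m$, and let $3I$
be its union with the two adjacent arcs of the same length. The family of
curves in $\wC\setminus\oZ$ joining $I$ to $\partial Z\setminus3I$ has extremal
width at most an absolute constant \cite[Theorem 1.1]{DL}.

\paragraph{P3. Pseudo-Siegel disks.}
For every $m$ there is a closed Jordan disk $\wZ=\wZ^m\supset\oZ$, with boundary
$\gamma=\gamma^m$, having the following properties.
\begin{enumerate}[label=(\alph*)]
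\item $\wZ\setminus\oZ$ is a finite union of \emph{fjords} of levels $k\ge m$. A
fjord of level $k$ is cut off from $\wC\setminus\oZ$ by a hyperbolic geodesic,
on the side away from $\infty$. Its \emph{base} on $\partial Z$ lies in a tile of
level $k$, at combinatorial distance at least $11\ell_{k+1}$ from the ends of
that tile.
\item The ends of the level-$m$ tiles $I$ cut $\gamma$ into arcs $\gamma_I$. The
family of all curves in $\wC$ joining $\gamma_I$ to the arcs not adjacent to it
has extremal width at most an absolute constant $K$.
\end{enumerate}
See \cite[Section 5, Lemma 11.4 and Section 11.4]{DL}. These facts are also
collected in \cite[Section 2]{QQ}: (a) is the construction there together with
property (P2), and (b) is the top-level case of property (P1), combined with
the lemma that bounded inner and outer geometry imply bounded geometry.

\paragraph{P4. Typical orbits.}
For any polynomial, the orbit of almost every point of the Julia set tends to
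the closure of the forward critical orbits. This is a theorem of Lyubich; see
\cite[Theorem 3.9]{McM94}.

\medskip
For $1\le j\le N$ and $k\ge m$, the point $c_j$ is at combinatorial distance
$\ell_{k+1}$ from $c_{j-q_{k+1}}$, which is an end of a level-$k$ tile. By P3(a),
the points $c_1,\ldots,c_N$ lie on $\gamma$ and in no base. We call them the
\emph{tips}. Consequently, for $0\le j\le N$, there is a univalent branch
\[
 k_j:\intr\wZ\longrightarrow\C
\]
of $f^{-j}$ fixing $0$. It extends to a homeomorphism of $\wZ$ onto its image,
and agrees with $f^{-j}$ on $\oZ$. The other branch of $f^{-1}$ on $\intr\wZ$ is
$2c-k_1$, and it takes its values in $\Omega$.

\subsection{The outer coordinate}
Let $E:\HH\to\Omega$ be the universal covering with deck transformation
$t\mapsto t+1$. It extends to a covering $\R\to\partial Z$. The \emph{outer length}
$|I|$ of an arc $I\subset\partial Z$ is the length of a lift; it equals the harmonic
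measure of $I$ from $\infty$. We use the same letter for an arc and its lift.

\begin{lemma}[Real bounds]\label{lem:real}
Two intersecting arcs with combinatorial lengths in $[\ell,4\ell]$ have comparable
outer lengths. These lengths tend to zero as $m\to\infty$, uniformly in $\theta$.
\end{lemma}

\begin{proof}
The double cover $f:\wC\setminus(\oZ\cup(2c-\oZ))\to\wC\setminus\oZ$ is invariant
under $z\mapsto2c-z$. By monotonicity of harmonic measure,
$|f^{-1}(I)|\ge|I|/2$. If $I$ has combinatorial length $\ell$ and $m\ge m_0$, then
$f^{-1}(I)$ misses $3I$, so $|\partial Z\setminus3I|\ge|I|/2$. Now P2 forces both
neighbors of $I$ to have outer length $\gtrsim|I|$. This proves the first
assertion. An arc of combinatorial length $\ell_{m+2}$ fits, together with one
neighbor, in an arc of combinatorial length $\ell_m$. Hence the largest outer
length drops by a definite factor every two levels.
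\end{proof}

\section{The collar tower and its height coordinate}

\subsection{Collars and outer branches}
For an interval $J\subset\R$, let $\mathcal P(J)$ be the closure of the set of
$t\in\HH$ at which $J$ subtends an angle of at least $\pi/2-\eps$. This is slightly
more than a half-disk. Consider a partition of $\partial Z$ into arcs of
combinatorial length in $[\ell,2\ell]$. By Lemma~\ref{lem:real} we can fix
$\eps>0$ so that, for each such arc $J$, the set $\mathcal P(J)$ misses the
vertical strips over the middle thirds of all the other arcs. The lift of a
short geodesic of $\wC\setminus\oZ$ is close to a semicircle. Thus, for
$m\ge m_0$, a fjord with base $J$ lies in $E(\mathcal P(J))$.

The \emph{box} over a tile $I$ is the rectangle $I+i[0,\Lambda|I|]$. We fix
$\Lambda$ so large that, over any twenty consecutive tiles, all the above sets
$\mathcal P(J)$ stay below a quarter of the height of the lowest box. Put
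\[
 D=D_m=\intr\Bigl(\oZ\cup\bigcup_IE(\text{box over }I)\Bigr),
 \qquad G_m=G_{D_m}(\cdot,0).
\]
The $D_m$ are decreasing Jordan domains with intersection $\oZ$. Let $w_I$ be the
image under $E$ of the center of the box over $I$. For $x\in I$ write $w(x)=w_I$.

\begin{lemma}[Outer branches]\label{lem:outer}
Let $J\subset\partial Z$ be an open arc containing none of $c_1,\ldots,c_j$. The
branch of $f^{-j}$ along $J$ lifts to a univalent map $g:\HH\to\HH$, real on $J$.
\begin{enumerate}
\item $g(\mathcal P(J))\subset\mathcal P(g(J))$.
\item If $J$ has center $x$ and combinatorial radius $2\ell$, the branch sends
$w(x)$ to within bounded $\Omega$-distance of $w(f^{-j}x)$. Its derivative at
$w(x)$, in the hyperbolic metric of $\Omega$, has modulus $\asymp1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $f^j:f^{-j}(\Omega)\to\Omega$ is a covering, so the branch continues over
$\HH$ and lifts to $g$. If $g(t)=g(t')$, then $t'=t+n$ for an integer $n$. The
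closed lift of the corresponding loop is contractible in $\Omega$. Deforming the
loop towards $\infty$ shows that $n=0$. By reflection, $g$ is univalent on
$\C\setminus(\R\setminus J)$. The sets $\mathcal P(J)$ are the upper halves of
hyperbolic neighborhoods of $J$ in this slit plane, so (i) is the Schwarz lemma.
For (ii), Lemma~\ref{lem:real} gives definite Koebe space around the arc of
combinatorial radius $\ell$ about $x$. This arc is mapped onto the corresponding
arc about $f^{-j}x$. Apply Koebe's theorem in the slit plane.
\end{proof}

\begin{lemma}[Location of pulled-back arcs]\label{lem:location}
For $0\le j\le N$, every tile $I$ and every $x\in f^{-j}(I)$, the arc
$k_j(\gamma_I)$ lies within bounded hyperbolic distance of $w(x)$ in $D$.
\end{lemma}

\begin{proof}
Write $\gamma'=k_j(\gamma)$, $\gamma'_I=k_j(\gamma_I)$ and $I'=f^{-j}(I)$. By
Lemma~\ref{lem:outer}(i), applied to the bases of the fjords,
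$\gamma'_I\subset E(\mathcal P(I'))\subset D$.

\emph{Separation.} Let $\Gamma$ be the union of the arcs of $\gamma$ other than
$\gamma_I$ and its two neighbors. By P3(b), the annulus
$\wC\setminus(\gamma_I\cup\Gamma)$ has modulus at least $1/K$. The point $\infty$
lies on the $\Gamma$-side of its core curve. Otherwise Brownian motion from
$\infty$ would first hit $\gamma$ outside $\Gamma$ with probability at least $1/2$,
although those three arcs lie in sets $E(\mathcal P(J))$ with $|J|$ small. So the
other side of the core curve is a bounded disk $\Delta\supset\gamma_I$, disjoint
from $\Gamma$, with $\operatorname{mod}(\Delta\setminus\gamma_I)\ge1/(2K)$. It
contains at most seven tips. Hence the component of $f^{-j}(\Delta)$ containing
$\gamma'_I$ maps onto $\Delta$ with degree at most $2^7$. That component surrounds
$\gamma'_I$ with definite modulus and misses $k_j(\Gamma)$. Therefore
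\begin{equation}\label{eq:sep}
 \dist(\gamma'_I,k_j(\Gamma))\gtrsim\diam\gamma'_I .
\end{equation}

\emph{Hitting probabilities.} Start Brownian motion at $w(x')$, or at a point of
$\partial D$ whose outer coordinate lies above $x'$. Let $J'=f^{-j}(J)$, with $J$
a tile, be one of the seven such arcs nearest to $x'$. With definite probability
the motion travels above all the sets $\mathcal P$ and then descends over the
middle third of $J'$. Its first contact with $\gamma'$ is then on $\gamma'_J$. When
it starts at $w(x')$, we can also require that it stay in $D$.

\emph{Conclusion.} Suppose that $b\in\partial D$ is within
$\eta\diam\gamma'_I$ of $\gamma'_I$. By \eqref{eq:sep} and Beurling's estimate,
Brownian motion from $b$ first hits $\gamma'$ on $\gamma'_I$ or one of its two
neighbors with probability $1-O(\sqrt\eta)$. The preceding paragraph bounds this
probability away from one. Thus
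$\dist(\gamma'_I,\partial D)\gtrsim\diam\gamma'_I$, and $\gamma'_I$ has bounded
hyperbolic diameter in $D$. It is hit from $w(x)$ with definite probability before
$\partial D$, so it is at bounded hyperbolic distance from $w(x)$.
\end{proof}

\subsection{Equidistribution of the tiles}

\begin{proposition}\label{prop:equi}
For every tile $I$ of level $m$, we have $G_m(w_I)\asymp1/N$.
\end{proposition}

\begin{proof}
Put $u_I=G_m(w_I)$. Let $P_I$ be the harmonic measure in $D$ of the top side of
the box over $I$. Then $P_I(w_I)\gtrsim1$ and $\sum_IP_I\le1$. By Harnack's
inequality and the maximum principle,
\begin{equation}\label{eq:greenP}
 G_D(z,z')\lesssim P_I(z')
\end{equation}
if $z$ is at bounded hyperbolic distance from $w_I$ and $z'$ is at definite
hyperbolic distance from $z$. Every $w_I$ is at definite hyperbolic distance from
$\wZ$. Taking $z=w_I$ and $z'=0$ gives $\sum_Iu_I\lesssim1$.

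Let $\omega$ be harmonic measure from $0$ in $\intr\wZ$. Given tiles $I$ and $J$,
choose $0\le j<N$ such that $f^{-j}(I)$ meets $J$. By conformal invariance,
$\omega(\gamma_I)$ is the harmonic measure of $k_j(\gamma_I)$ from $0$ in
$k_j(\intr\wZ)$. On that arc the superharmonic function $G_D(\cdot,w_J)$ is
$\gtrsim1$, by Lemma~\ref{lem:location}. Hence
\[
 \omega(\gamma_I)\lesssim u_J\qquad\text{for all }I,J .
\]
There are $N$ tiles. Choosing $I$ with $\omega(\gamma_I)\ge1/N$ gives
$u_J\gtrsim1/N$ for all $J$. Choosing $J$ with $u_J\lesssim1/N$ gives
$\omega(\gamma_I)\lesssim1/N$ for all $I$. Finally $G_D(\cdot,w_J)$ is harmonic
near $\wZ$, so \eqref{eq:greenP} yields
\[
 u_J=\int_\gamma G_D(z,w_J)\,d\omega(z)
 \lesssim\frac1N\sum_IP_I(w_J)\le\frac1N .\qedhere
\]
\end{proof}

\subsection{The height coordinate}
Let $\psi:(\D,0)\to(D,0)$ be a Riemann map, and put
\[
 \pi=\pi_m:\HH\to D\setminus\{0\},\qquad \pi(\zeta)=\psi(e^{2\pi i\ell\zeta}).
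\]
The period $1/\ell$ is large. At $x=\pi(\zeta)$ define the \emph{height} and the
\emph{scale} by
\[
 y_m(x)=\im\zeta=\frac{G_m(x)}{2\pi\ell},\qquad r_m(x)=|\pi'(\zeta)| .
\]
We drop the index when the level is clear. Koebe's theorem gives
\begin{equation}\label{eq:scale}
 \dist(x,\partial D_m)\asymp y_m(x)\,r_m(x)\qquad\text{if }0<G_m(x)\le1 .
\end{equation}
We identify subsets of $D\setminus\{0\}$ with their lifts to $\HH$. In the next
two lemmas, lengths and distances refer to the coordinate $\zeta$.

\begin{lemma}[Geometry in the height coordinate]\label{lem:height}
There are absolute constants $b,B>0$ with the following properties.
\begin{enumerate}
\item For $0\le j\le N$, the curve $k_j(\gamma)$ lies in $\{4b\le y\le B\}$. Hence
$\{y>B\}\subset\intr\wZ$ and $k_j(\wZ)\subset\{y\ge4b\}$.
\item Number the lifted arcs of $\gamma$ from left to right. If $\zeta$ lies on one
of them and $\zeta'$ lies $n\ge0$ arcs later, then
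$C^{-1}n-C\le\re(\zeta'-\zeta)\le Cn+C$. In particular, a vertical strip of
bounded width contains boundedly many tips, and every vertical strip of some
absolute width contains at least two.
\item Each point of $\wZ$ with $y\le B$ is joined to the point above it at height
$B+1$ by a path in $\wZ$ of bounded diameter.
\item Each point of the line $y=b$ is at bounded $\Omega$-distance from a
nearby point $w_I$, and conversely.
\end{enumerate}
\end{lemma}

\begin{proof}
Proposition~\ref{prop:equi} gives $y(w_I)\asymp1$. Thus (i) follows from
Lemma~\ref{lem:location} and the minimum principle for $G_m$. Consecutive points
$w_I$ are at bounded hyperbolic distance. The top sides of the boxes lift to
ordered disjoint intervals of $\R$. Each has definite harmonic measure from the
corresponding $w_I$, so it has definite length and is at bounded distance from
$w_I$. Together with Lemma~\ref{lem:location}, this proves (ii).

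For (iii), go straight up. If the path meets $\gamma$, follow $\gamma$ to its
highest point on the same vertical line and continue upwards. By (ii) this
uses boundedly many arcs.

For (iv), take $b<y(w_I)$ for all $I$. The map $\pi^{-1}\circ E$ is univalent on a
box and reflects across its top side. By Koebe's theorem, the segment from the
center of the box to the top has an image of bounded diameter. This image crosses
$y=b$, at bounded $\Omega$-distance from $w_I$. Since $\{0<y<4b\}\subset\Omega$,
segments of bounded length on $y=b$ have bounded $\Omega$-length.
\end{proof}

\begin{lemma}[Two almost translations]\label{lem:translations}
There are absolute constants $L\in\mathbb N$ and $R_0\ge10$ such that the
following hold.
\begin{enumerate}
\item The branch $k_N$ has a lift $F$ with $|F-\id|\lesssim1$ on $\wZ$, and
$|F(\zeta)-\zeta|\to\ell_{m+1}/\ell_m$ as $\im\zeta\to\infty$.
\item There are $j\le N$ with $L\ell\le\dist(j\theta,\mathbb Z)\le(L+2)\ell$. For
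any such $j$, the branch $k_j$ has a lift $S=\id+\tau$ on $\wZ$ such that
$|\tau|\lesssim1$, $|\im\tau|\le B$, and $\re\tau$ has constant sign and
modulus at least $10(B+1)$.
\item Every disk of radius $R_0/2$ centered at height at least $B$ meets $\oZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
The difference between a lift of $k_j$ and the identity descends to a
holomorphic function on $\intr\wZ$, continuous on $\wZ$. Its value at $0$ is
$-j\theta/\ell$ modulo $1/\ell$. The rotation by $-N\theta$ shifts tiles by a bounded
number of places. The rotation in (ii) shifts them in a fixed direction by
between $L/2-3$ and $L+4$ places. By Lemmas~\ref{lem:location}
and~\ref{lem:height}, the inequalities in (i) and (ii) hold on $\gamma$ for a
suitable lift, if $L$ is large. The maximum principle extends them to $\wZ$.
The index $j$ exists because the first $N$ multiples of $\theta$ leave gaps
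shorter than $2\ell$.

For (iii), suppose $\re\tau>0$ and fix a vertical line. The map $S$ is a
homeomorphism of the lift of $\oZ\setminus\{0\}$. Each full $S$-orbit in this set
has a first point on or to the right of the line, at bounded distance from it.
Move the orbit along an internal ray of $Z$, from a tip near the line to the
origin. The height of its first point varies continuously, except for jumps of
size at most $B$. It starts at a bounded value, and it tends to infinity because
the orbits lie on invariant circles shrinking to $0$. So it passes within
bounded distance of every height at least $B$.
\end{proof}

\section{Landing sets and copies of cells}\label{sec:landing}

Fix an absolute constant $R\ge R_0$; its value is chosen in the proof of
Proposition~\ref{prop:step}. A \emph{cell} of level $m$ is a set
$Q=\pi_m(\{|\zeta-\zeta_0|<R\})$ with $\im\zeta_0>B+2R$. Its \emph{height} is
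$\im\zeta_0-R$. Let $2Q\subset\intr\wZ$ be the image of the disk of radius $2R$.
Put
\[
 W_m=\{y_m>b\},\qquad h_m=q_{m+1}^{-1/2},
\]
where $0\in W_m$. The \emph{landing set} is
\[
 X_m=\{z\in\C:\text{the orbit of $z$ enters $W_m$, and }
 G_m\le h_m\text{ at its first entry}\}.
\]
In this section $Y>B+R$ is fixed. Constants and $m_0$ may depend on $Y$.

\begin{definition}
A point $z$ \emph{sees} a cell $Q$ if, for some $n\ge0$, there is a univalent
branch $\phi$ of $f^{-n}$ on $2Q$ with $\dist(z,\phi(Q))\lesssim\diam\phi(Q)$.
\end{definition}

\begin{lemma}[Small disks near the Siegel disk]\label{lem:small}
There is $\rho\in(0,b/4)$ with the following property. Let $U$ be the image under
$\pi$ of a disk of radius $\rho$ centered at height at least $b$. If a component
$U_1$ of $f^{-1}(U)$ meets $\oZ$, then $U_1\subset\{y>2b\}$.
\end{lemma}

\begin{proof}
Take $x_1\in U_1\cap\oZ$ and put $x=f(x_1)$. Let $U^+$ be the disk of radius $b$
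about $x$ in the height coordinate. Let $U_1^+$ be the component of $f^{-1}(U^+)$
containing $x_1$. The annulus $U_1^+\setminus\overline{U_1}$ has modulus at least
$\frac1{4\pi}\log\frac b{2\rho}$. On $\oZ$ the map $S$ commutes with $f$, and
$S(x)\notin U^+$. Hence this annulus separates $U_1$ from $S(x_1)$ and $\infty$.
The Euclidean distance from $x_1$ to $S(x_1)$ is $\lesssim r(x_1)$. So
$\diam U_1/r(x_1)$ tends to zero uniformly with $\rho$. Since $y(x_1)\ge4b$, the
lemma follows.
\end{proof}

\begin{lemma}[Nearby copies]\label{lem:bubble}
For every $x$ with $y(x)=b$ there are a cell $Q$ of height $Y$ and a univalent
inverse branch $\phi:2Q\to\Omega$ of an iterate, such that $\phi(Q)$ has definite
$\Omega$-diameter and is at bounded $\Omega$-distance from $x$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:height}(iv), it suffices to treat the points $w(x)$,
$x\in\partial Z$.

\emph{Near the critical point.} In the height coordinate, go up vertically from
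$\R$ towards $v$ until just before meeting $\gamma$. Then follow the outer side of
$\gamma$ to $v$. This gives a slit of bounded diameter which meets $\wZ$ only at
$v$ and crosses the line $y=b$ exactly once. Its complement $V$ in $D$ is simply
connected and contains $\wZ\setminus\{v\}$. Thus $k_1$ extends to $V$, and the other
branch $2c-k_1$ maps $V$ into $\Omega$. Crossing the slit exchanges the two
branches.

Choose points $\zeta_\pm$ on $y=b$, at a large fixed distance on the two sides of
the slit. The vertical half-lines above them have clearance more than $2R$ from
the slit. Take $x_1\in\partial Z$ at combinatorial distance $3\ell$ from $v$. By
Lemma~\ref{lem:outer}(ii), a branch of $f^{-1}$ sends $w(x_1)$ to within bounded
$\Omega$-distance of $w(c)$, with hyperbolic derivative $\asymp1$. Continue this
branch to the line $y=b$, and along the line to $\zeta_+$ and to $\zeta_-$. At
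one of these two points it becomes $2c-k_1$. From that point, continue
vertically to the center of a cell $Q$ of height $Y$. Along the whole path the
branch maps disks of definite radius univalently into $\Omega$, and at the end it
maps $2Q$ into $\Omega$. Koebe's theorem proves the assertion for $w(c)$.

\emph{At any other point.} Given $x\in\partial Z$, let $j\ge0$ be minimal such that
$f^j(x)$ is at combinatorial distance less than $2\ell$ from $c$. The arc of
radius $2\ell$ about $f^j(x)$ contains none of $c_1,\ldots,c_j$. The point
$w(f^jx)$ is at bounded $\Omega$-distance from $w(c)$. Pull back the copy just
constructed, using Lemma~\ref{lem:outer}(ii) and Koebe's theorem for $g$ on $\HH$.
\end{proof}

\begin{proposition}[Landing points see cells]\label{prop:see}
Every $z\in X_m$ sees a cell of level $m$ and height at least $Y$, whose center
satisfies $G_m\le h_m$.
\end{proposition}

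\begin{proof}
Let $x=f^n(z)$ be the first entry into $W_m$. Let $\sigma$ be the vertical segment
from $x$ to height $\max\{y(x),Y+R\}$, and let $Q$ be the cell centered at its upper
end. For large $m$, this center and the centers of all cells of height $Y$
satisfy $G_m\le h_m$. If $n=0$, then $z$ sees $Q$ through the identity.

Suppose $n\ge1$. Lift $\sigma$ under $f$, starting at $f^{n-1}(z)\notin W_m$. Until
the lift meets $\overline{W_m}$, Lemma~\ref{lem:small} shows that the disks of
radius $\rho$ along $\sigma$ pull back into $\Omega$. These pullbacks are
univalent, and so are all their further pullbacks.

If the lift never meets $\overline{W_m}$, the branch at the end of $\sigma$ is not
$k_1$, by Lemma~\ref{lem:height}(i). So it is $2c-k_1$, and it maps $2Q$ into
$\Omega$. Pulling back along the rest of the orbit and applying Koebe's theorem
along $\sigma$, we find that $z$ sees $Q$.

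Otherwise an initial part of the lift joins $f^{n-1}(z)$ to the line $y=b$. It has
bounded $\Omega$-length, by the Schwarz lemma. Lemma~\ref{lem:bubble} gives a copy
of a cell of height $Y$, of definite $\Omega$-diameter and at bounded
$\Omega$-distance from $f^{n-1}(z)$. Every inverse branch continues along paths in
$\Omega$, so $z$ sees that cell by Koebe's theorem.
\end{proof}

\section{The area inequality and the zero-area criterion}\label{sec:criterion}

Let $G_Z$ be the Green function of $Z$ with pole at $0$. It is $f$-invariant on
$Z$. The \emph{depth} of a point whose orbit enters $Z$ is the eventual value of
$G_Z$ along its orbit. For an interval $T\subset(0,\infty)$, define the
\emph{loss set}
\[
 L(T)=\{z:\text{the orbit of $z$ enters $Z$ and its depth lies in }T\}.
\]
All loss sets lie in $\{|z|\le2\}$, and disjoint intervals give disjoint loss
sets.

\begin{proposition}[Landing--loss inequality]\label{prop:pairing}
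Let $\theta$ be eventually golden and let $m\ge m_0(Y)$. Suppose that
\begin{equation}\label{eq:density}
 \area\{x\in Q\cap Z:G_Z(x)\in T\}\ge\delta\area Q
\end{equation}
for every level-$m$ cell $Q$ of height at least $Y$ whose center satisfies
$G_m\le h_m$. Then $\delta\area X_m\le C(Y)\area L(T)$.
\end{proposition}

\begin{proof}
Let $z\in X_m$ see $Q$ through $\phi$. The same branch carries the set in
\eqref{eq:density} into $L(T)$, with bounded distortion. So there is a disk
$\Delta_z$ centered at $z$ with $\area(L(T)\cap\Delta_z)\gtrsim\delta\area\Delta_z$.
The radii are bounded, since $L(T)$ has finite area. By Vitali's lemma, there
are disjoint disks $\Delta_z$ whose fivefold enlargements cover $X_m$. Sum over
these disks.
\end{proof}

Now let $\theta$ be a Brjuno number, so that $f_\theta$ has a Siegel disk
\cite{Yoccoz95}. Put $\theta_n=[0;a_1,\ldots,a_n,1,1,\ldots]$.

\begin{theorem}[Divergent loss implies zero area]\label{thm:criterion}
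Suppose there are $Y>B+R$, levels $m_i\ge m_0(Y)$, numbers $\delta_i>0$ and pairwise
disjoint intervals $T_i$, such that for each $i$ and all large $n$ the map
$f_{\theta_n}$ satisfies:
\begin{enumerate}
\item $G_{m_i}\le h_{m_i}/2$ on $\partial Z$;
\item the hypothesis of Proposition~\ref{prop:pairing} holds for $m_i$, $T_i$ and
$\delta_i$.
\end{enumerate}
If $\sum_i\delta_i=\infty$, then $\area J(f_\theta)=0$.
\end{theorem}

\begin{proof}
Fix $m=m_i$. For large $n$, the numbers $N$ and $h_m$ do not depend on $n$. We
claim that almost every $z\in J(f_\theta)$ belongs to $X_m(\theta_n)$ for all large
$n$.

\emph{Entry.} Each point of $\gamma$ is at bounded distance, in the height
coordinate, from two distinct tips. As $n\to\infty$ the tips converge to the
first $N$ points of the critical orbit of $f_\theta$. These are distinct, since a
polynomial with a Siegel disk has an infinite critical orbit. Hence $r_m$ is
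bounded below on $\gamma$, and $W_m(\theta_n)$ contains the $\eta$-neighborhood of
the critical orbit of $f_{\theta_n}$, with $\eta>0$ independent of $n$. By P4, for
almost every $z\in J(f_\theta)$ there are $k$ and $j$ with
$|f_\theta^k(z)-f_\theta^j(c)|<\eta/2$. For large $n$, the $f_{\theta_n}$-orbit of
$z$ therefore enters $W_m(\theta_n)$ by time $k$.

\emph{Depth at entry.} Suppose that $G_m>h_m$ at the first entry, for infinitely
many $n$. By (i) and the maximum principle, the entry point lies in $Z$ and
satisfies $G_Z>h_m/2$. It belongs to $\varphi_n(\{|u|\le e^{-h_m/2}\})$, where
$\varphi_n:\D\to Z$ linearizes $f_{\theta_n}$. The maps $\varphi_n$ are uniformly
bounded. Any limit is either zero or a linearizing map of $f_\theta$, so its image
lies in the Siegel disk of $f_\theta$. Passing to a subsequence, some iterate of
$z$ lies in that disk. This contradicts $z\in J(f_\theta)$ and proves the claim.

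By Fatou's lemma and Proposition~\ref{prop:pairing}, for every $M$,
\[
 \area J(f_\theta)\sum_{i\le M}\delta_i
 \le\liminf_{n\to\infty}\sum_{i\le M}\delta_i\area X_{m_i}(\theta_n)
 \le4\pi C(Y).
\]
Let $M\to\infty$.
\end{proof}

\part*{\Large Part II. The Diophantine application}
\addcontentsline{toc}{part}{Part II. The Diophantine application}

\section{The return map at large heights}

We return to eventually golden rotation numbers. In this section $F$ and $S$ are
the lifts in Lemma~\ref{lem:translations}, and
\[
 \alpha=\alpha_m=\ell_{m+1}/\ell_m .
\]

\begin{lemma}[Nondegeneracy]\label{lem:nondeg}
For each $Y>B+2$ there is $\eta(Y)>0$ such that $\max|F-\id|\ge\eta(Y)$ on every
closed unit disk centered at height $Y$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of maps, levels and disks with
$\max|F-\id|\to0$. Translate the centers to $iY$. Take a rectangle
$\mathcal R=\{|\re\zeta|<M,\ b<\im\zeta<Y+2\}$, where $M$ is absolute and so large
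that $\mathcal R$ contains a tip together with its path from
Lemma~\ref{lem:height}(iii). The number of tips in a neighborhood of $\mathcal R$ is
bounded. Pass to a subsequence so that they converge to a finite set $\mathcal T$,
and adjust $M$ so that $\mathcal T$ misses $\partial\mathcal R$. After affine
normalizations of the dynamical plane, we may also assume that $\pi$ converges
on $\mathcal R$ to a univalent map.

The function $\pi\circ F$ is a branch of $f^{-N}\circ\pi$. It continues along every
path in $\mathcal R$ that avoids the tips, and is univalent on disks that avoid
them. By Koebe's theorem and the identity theorem, its continuation along any
fixed path in $\mathcal R\setminus\mathcal T$ has the same limit as $\pi$. Different
branches of $f^{-N}$ on a disk have disjoint images. So, far enough along the
sequence, continuation around each point of $\mathcal T$ is trivial.

The branch is thus single-valued outside small disks about $\mathcal T$. It sends
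the boundary of each such disk to a Jordan curve on which $f^N$ is injective. By
the argument principle it extends over the disk. We obtain a holomorphic branch
of $f^{-N}$ on $\pi(\mathcal R)$. It agrees with $k_N$ above height $B$, and hence
along the chosen path in $\wZ$. So it sends a tip $c_j$ to $c_{j-N}$, which is a
critical point of $f^N$. This is impossible.
\end{proof}

\begin{lemma}[Size of the displacement]\label{lem:displacement}
There are absolute constants $Y_1,\kappa_1>0$ such that, whenever
$\im\zeta_0\ge Y_1$, there is a number $\sigma$ with
\begin{equation}\label{eq:sigma}
 \alpha\lesssim\sigma\lesssim\alpha+e^{-\kappa_1\im\zeta_0}
\end{equation}
and the following properties. On the disk $|\zeta-\zeta_0|\le2R_0$ we have
$|F-\id|\lesssim\sigma$. On every continuum of diameter at least one in this disk
we have $\max|F-\id|\gtrsim\sigma$.
\end{lemma}

\begin{proof}
We use the usual construction of a Fatou coordinate, as in \cite{Yoccoz95}.
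Assume $\re\tau>0$; the other case is symmetric. By Cauchy's estimate,
$|\tau'|\le1/100$ above an absolute height $Y'$. Put $x_0=\re\zeta_0$. The map
\[
 (u,y)\longmapsto x_0+iy+u\,\tau(x_0+iy),\qquad0\le u\le1,\quad y>Y',
\]
is uniformly bi-Lipschitz onto a fundamental strip for $S$. So the strip, with
its sides glued by $S$, is uniformly quasiconformally equivalent to
$\HH/\mathbb Z$. Uniformization gives a univalent $\Phi$ with
$\Phi\circ S=\Phi+1$, and $\im\Phi\asymp y$ at large heights. The functional
equation extends $\Phi$ univalently to a vertical half-strip of any fixed width,
above a fixed height. There $|\Phi'|\asymp1$, by Koebe's theorem and
$|\tau|\asymp1$.

At large heights $F\circ S=S\circ F$, since both sides lift the branch of the same
inverse iterate that fixes $0$, and both have bounded displacement. Thus
$\Phi\circ F-\Phi$ is bounded and $S$-invariant. We can write
\[
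 \Phi\circ F-\Phi=\chi(e^{2\pi i\Phi}),\qquad\chi(u)=\sum_{n\ge0}\chi_nu^n,
\]
where $\chi$ is holomorphic and uniformly bounded on a disk $|u|<u_*$ of absolute
radius. Moreover $|\chi(e^{2\pi i\Phi})|\asymp|F-\id|$. By
Lemma~\ref{lem:translations}(i), $|\chi_0|\asymp\alpha$. By
Lemma~\ref{lem:nondeg}, $\max_{|u|\le u_*/2}|\chi|\gtrsim1$. So there is an
absolute $n_0$ with $\max_{n\le n_0}|\chi_n|\gtrsim1$.

Put $u_0=e^{2\pi i\Phi(\zeta_0)}$ and $\sigma=\max_{n\le n_0}|\chi_nu_0^n|$. Then
\eqref{eq:sigma} holds, and $\sigma\gtrsim|u_0|^{n_0}$. On bounded sets, the
function $u\mapsto\chi(u_0u)/\sigma$ differs by $O(|u_0|)$ from a polynomial of
degree at most $n_0$ whose largest coefficient has modulus one. Such polynomials
form a compact family not containing zero. The map $e^{2\pi i\Phi}/u_0$ sends the
disk in the statement into a fixed bounded set, and sends its continua of
diameter at least one to continua of definite diameter. Both assertions follow
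if $Y_1$ is large.
\end{proof}

\section{Comparison of consecutive levels}

\subsection{Green functions}

\begin{lemma}\label{lem:green}
There is an absolute $C$ such that, with $e_m=C\ell_m(1+\log(1/\alpha_m))$,
\[
 G_{m+1}\ge G_m-e_m .
\]
Consequently, with $E_m=\sum_{k\ge m}e_k$, we have $G_m\le E_m$ outside $Z$, and
\begin{equation}\label{eq:greenZ}
 G_m-E_m\le G_Z\le G_m .
\end{equation}
\end{lemma}

\begin{proof}
Let $c_j$, $1\le j\le q_{m+2}$, be a tip of level $m+1$. At most
$a_{m+2}\le1/\alpha$ iterates of $F$ send it to a tip of level $m$, whose height is
at most $B$. Suppose $y_m(c_j)>C'(1+\log(1/\alpha))$ with $C'$ large. By
Lemma~\ref{lem:displacement} and induction, each of these iterates moves the point
by $O(\alpha)$. The total motion is then bounded independently of $C'$, which is a
contradiction. So $G_m\lesssim\ell_m(1+\log(1/\alpha))$ at all these tips.

The function $G_m$ is positive and harmonic on $D_{m+1}\setminus\{0\}$. By
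Lemma~\ref{lem:height} at level $m+1$ and Harnack's inequality, the same bound
holds on $\gamma^{m+1}$. Apply the maximum principle to $G_m$ outside
$\gamma^{m+1}$, and to $G_m-G_{m+1}$ inside it. This proves the first inequality.

A point with $G_m>E_m$ lies in every $D_k$, hence in $\oZ$. The set of these
points is open, so it lies in $Z$. The maximum principle in $Z$ gives
\eqref{eq:greenZ}.
\end{proof}

\subsection{Exponential gain of height}

\begin{lemma}[Passage to the next level]\label{lem:climb}
Let $U$ be the image under $\pi_m$ of a disk of radius $R_0$ centered at height at
least $Y\ge Y_1$. Suppose that $\sigma_*=\alpha_m+e^{-\kappa_1Y}$ is smaller than a
suitable absolute constant. Then $U$ contains disjoint cells of level $m+1$ and
height $\gtrsim1/\sigma_*$, which cover a definite proportion of its area.
\end{lemma}

\begin{proof}
Let $\sigma\lesssim\sigma_*$ be given by Lemma~\ref{lem:displacement}, and let $r$ be
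the value of $r_m$ at the center of $U$. Since $\alpha_m$ is small,
$j=Lq_{m+1}$ is at most $q_{m+2}$. So it is an admissible index in
Lemma~\ref{lem:translations}(ii) at level $m+1$. Let $S'$ be the corresponding
branch of $f^{-j}$ on $\wZ^{m+1}$. In the dynamical plane,
\[
 |S'(x)-x|\asymp r_{m+1}(x)\qquad(x\in\wZ^{m+1}\setminus\{0\}).
\]
On $U$, the iterate $F^L$ defines a univalent branch of the same $f^{-j}$. By
Cauchy's estimate $F'=1+O(\sigma)$, so $|F^L-\id|\asymp|F-\id|$. The two branches
agree on $U\cap\oZ$. Hence they agree along every path in $U\cap\wZ^{m+1}$ starting
on $\oZ$. At each point $x=\pi_m(\zeta)$ of such a path,
\begin{equation}\label{eq:speed}
 r_{m+1}(x)\asymp r\,|F(\zeta)-\zeta|\lesssim\sigma r .
\end{equation}

By Lemma~\ref{lem:translations}(iii), there is $x_0\in\oZ$ in the concentric disk
of radius $R_0/2$. Use Lemma~\ref{lem:height}(iii) at level $m+1$ to join $x_0$
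within $\wZ^{m+1}$ to a point with $y_{m+1}>B$. By \eqref{eq:speed} at $x_0$, this
path has Euclidean diameter $O(\sigma r)$. Continue along the vertical half-line
of level $m+1$, parametrized by $y_{m+1}$. This curve tends to $0$, so it leaves
$U$.

By \eqref{eq:speed}, its speed in the coordinate of level $m$ is $O(\sigma)$. When it
first reaches distance one from $x_0$ in that coordinate, it therefore has
$y_{m+1}\gtrsim1/\sigma$. The next part of the curve, up to distance two, is a
continuum of diameter at least one. By Lemma~\ref{lem:displacement}, it contains
a point $x_1$ at which $|F-\id|\gtrsim\sigma$. Thus
\[
 y_{m+1}(x_1)\gtrsim1/\sigma,\qquad r_{m+1}(x_1)\asymp\sigma r .
\]
Consider the disk of radius $\eta/\sigma$ about $x_1$ in the coordinate of level
$m+1$, with $\eta$ a small absolute constant. By \eqref{eq:sigma},
$1/\sigma\lesssim\ell_m/\ell_{m+1}$, which is much smaller than the period
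$1/\ell_{m+1}$. So $\pi_{m+1}$ is univalent on the doubled disk. By Koebe's theorem,
the image of the disk lies in $U$ and has area $\asymp r^2$. All its points have
$y_{m+1}\gtrsim1/\sigma$. Pack it with disks of radius $R$.
\end{proof}

Put $t_m=1/\ell_m$.

\begin{proposition}[One step of the loss estimate]\label{prop:step}
There are absolute constants $\eps_0,\kappa,Y_2>0$ with the following property.
For every $m\ge m_0$ and $Y\ge Y_2$ there is a level $m'>m$ with
\[
 t_{m'-1}\le e^Yt_m
\]
such that every level-$m$ cell $Q\subset\{G_m\le1\}$ of height at least $Y$
contains disjoint level-$m'$ cells of height at least $e^{\kappa Y}$ and total
area at least $\eps_0\area Q$.
\end{proposition}

\begin{proof}
Let $M=e^{\kappa_2Y}$, with $0<\kappa_2<1$ to be chosen, and let $n\ge m$ be the last
level with $t_n\le Mt_m$. Since $\ell_{k+2}<\ell_k/2$,
\[
 \sum_{k=m}^{n-1}e_k\lesssim\ell_m(1+\kappa_2Y).
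\]
On $Q$ we have $G_m\ge2\pi\ell_mY$. Choose $\kappa_2$ small and $Y_2$ large. Then
Lemma~\ref{lem:green} gives $G_n\ge G_m/2$ on $Q$. Using \eqref{eq:scale} and
$D_n\subset D_m$, we obtain
\begin{equation}\label{eq:jump}
 y_n\ge\frac{t_n}{2t_m}\,y_m,\qquad r_n\le C_1\frac{t_m}{t_n}\,r_m
 \qquad\text{on }Q,
\end{equation}
where $C_1$ is absolute and does not depend on $R$. Let $Q'\subset Q$ be the image
of the concentric disk of radius $R/2$. We now fix $R$ so large, compared with
$C_1R_0$, that every level-$n$ disk of radius $R_0$ centered in $Q'$ lies in $Q$.

If $t_n\ge\sqrt M\,t_m$, take $m'=n$. By \eqref{eq:jump}, every level-$n$ cell
centered in $Q'$ lies in $Q$ and has height at least $\sqrt M$, once $Y_2$ is large.
Cells have bounded eccentricity. So Vitali's lemma selects disjoint ones covering
a definite proportion of $Q$.

Otherwise $\alpha_n=t_n/t_{n+1}<M^{-1/2}$, and we take $m'=n+1$. Select in the same
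way disjoint level-$n$ disks of radius $R_0$, centered in $Q'$ and covering a
definite proportion of $Q$. Their centers have height at least $Y/2$. In each of
them, Lemma~\ref{lem:climb} gives level-$m'$ cells of height
\[
 \gtrsim\bigl(M^{-1/2}+e^{-\kappa_1Y/2}\bigr)^{-1}.
\]
In both cases the assertion holds for a small absolute $\kappa$.
\end{proof}

\section{Arithmetic estimate and conclusion}\label{sec:conclusion}

Let $\theta$ satisfy \eqref{eq:arith}. That condition for $s$ implies the same
condition for $s+1$, so we assume $s\ge2$. It holds with common constants for
$\theta$ and for all $\theta_n$ with $n$ large. From now on, constants may depend
on $\theta$ and $s$, but not on $m$ or $n$.

\subsection{The number of steps}
Put $\nu=\log_{s+1}$. For large $t$ we have $\nu(t^2)\le\nu(t)+1$. Since
$q_{m+1}<t_m<2q_{m+1}$, there is $A\ge1$ such that, for all large $m$,
\begin{equation}\label{eq:nu}
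 \nu(t_{m+1})\le\nu(t_m)+A .
\end{equation}
Equivalently, $\log t_{m+1}\le H(t_m)$, where $H(t)=\exp_{s-1}(e^A\log_st)$.

We have $\log H(t)=g_{s-2}(\log t)$, where $g_0(u)=e^A\log u$ and
$g_{k+1}(u)=\exp g_k(\log u)$. By induction, $g_k'(u)\to0$ as $u\to\infty$. Hence
$H(t)=t^{o(1)}$, and $H(t)/\sqrt t$ is eventually decreasing. As $t_{k+2}>2t_k$, it
follows that
\begin{equation}\label{eq:tail}
 E_m\lesssim\sum_{k\ge m}\frac{H(t_k)}{t_k}\lesssim\frac{H(t_m)}{t_m},
 \qquad\text{and so}\qquad E_m\le h_m/2\quad\text{for large }m .
\end{equation}
The same sum shows that $\theta$ is a Brjuno number.

Write $\nu_m=\nu(q_{m+1})$, computed for $\theta$.

\begin{proposition}[Loss in a cell]\label{prop:loss}
There are constants $Y_0$ and $A_*$ with the following property. Define $\beta_m$ by
\[
 \nu(1/\beta_m)=\nu_m+A_*\log\nu_m .
\]
For all large $m$ and all $n>m$, the map $f_{\theta_n}$ satisfies the hypothesis of
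Proposition~\ref{prop:pairing} with
\[
 Y=Y_0,\qquad T=[\beta_m,2h_m],\qquad\delta=(\log\nu_m)^{-A_*}.
\]
\end{proposition}

\begin{proof}
Let $Q$ be a level-$m$ cell of height at least $Y_0$ whose center satisfies
$G_m\le h_m$. For large $m$ we have $G_k\le G_m\le2h_m\le1$ on $Q$, for all $k\ge m$.
Apply Proposition~\ref{prop:step} repeatedly. We obtain levels
$m=k_0<k_1<\cdots$ and heights $Y^{(0)}=Y_0$, $Y^{(j+1)}=e^{\kappa Y^{(j)}}$. At
stage $j$, a proportion at least $\eps_0^{\,j}$ of $Q$ is covered by cells of level
$k_j$ and height at least $Y^{(j)}$. Put
\[
 \lambda_j=\nu(t_{k_j}),\qquad\mu_j=\log_sY^{(j)}=\nu\bigl(e^{Y^{(j)}}\bigr).
\]
If $Y_0$ is large, then $\mu_0\ge2$ and $\mu_{j+1}\ge\mu_j^2$, so
$\mu_j\ge2^{2^j}$. Proposition~\ref{prop:step} and \eqref{eq:nu} give
\[
 \lambda_{j+1}\le\max\{\lambda_j,\mu_j\}+A+1 .
\]
Stop at the first $j$ with $\mu_j\ge\lambda_j+A+1$. Before that stage,
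$\lambda_{j+1}\le\lambda_j+2A+2$. Since $\lambda_0\le\nu_m+1$, we stop with
\begin{equation}\label{eq:stop}
 j\lesssim\log\log\nu_m,\qquad\lambda_j\le\nu_m+1+(2A+2)j .
\end{equation}

Write $k=k_j$. We have $\log_sH(t_k)=\lambda_j+A$. So the stopping condition makes
$Y^{(j)}/H(t_k)$ larger than any given constant, once $m$ is large. By
\eqref{eq:tail}, $E_k\le\pi\ell_kY^{(j)}$. On the final cells
$G_k\ge2\pi\ell_kY^{(j)}$. By Lemma~\ref{lem:green}, these cells lie in $Z$, and on
them
\[
 \ell_k\le G_Z\le G_m\le2h_m .
\]
For a suitable $A_*$, \eqref{eq:stop} gives $\ell_k\ge\beta_m$ and
$\eps_0^{\,j}\ge(\log\nu_m)^{-A_*}$.
\end{proof}

\subsection{Choice of levels and conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $m_1$ large, and let $m_{i+1}$ be the first level $m>m_i$ with
$2h_m<\beta_{m_i}$. The intervals $T_i=[\beta_{m_i},2h_{m_i}]$ are pairwise
disjoint. By minimality and \eqref{eq:nu},
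\[
 \nu_{m_{i+1}}\le\nu_{m_i}+O(\log\nu_{m_i}).
\]
Hence $\nu_{m_i}=O(i^2)$. The numbers $\delta_i=(\log\nu_{m_i})^{-A_*}$ therefore
satisfy
\[
 \delta_i\gtrsim(\log i)^{-A_*}\quad(i\ge2),\qquad\sum_i\delta_i=\infty .
\]
Condition (i) of Theorem~\ref{thm:criterion} follows from Lemma~\ref{lem:green} and
\eqref{eq:tail}. Condition (ii) is Proposition~\ref{prop:loss}. We conclude that
$\area J(f_\theta)=0$.
\end{proof}

\end{document}
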